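\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{url}

\newcommand{\C}{{\mathbb C}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Vbar}{\overline{V}}
\newcommand{\Obar}{\overline{\mathcal O}}
\newcommand{\nr}{{\text{\rm nr}}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\Ht}{\operatorname{Ht}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\GL}{\operatorname{GL}}
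\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}%
  {\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newenvironment{ProofOf}[1]{\par\noindent{\sc Proof of #1:}}%
  {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
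\newtheorem{Remark}[Proposition]{Remark}
\newtheorem{Example}[Proposition]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[The number of $n$-coverings]%
{Minimisation, reduction and the number of $n$-coverings of an abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We bound the $n$-Selmer group of an arbitrary abelian variety over a number
field~$K$, uniformly in $n$ and in the conductor~$N$. For an elliptic curve
its order is at most $C^n N^{C\sqrt{n\log n}}$, where $C$ depends only on~$K$.
For $n$ prime, the usual argument with class numbers gives $(nN)^{Cn^2}$.
In dimension~$g$ we find that the $p$-rank of the Tate--Shafarevich group is
$O(p^g/\log p)$. The results are unconditional and hold in every rank.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{intro}

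Fix a number field $K$ and an abelian variety $A/K$ of dimension~$g$. The
$n$-coverings of $A$ with points over every completion of $K$ form a group
$\Sel^{(n)}(A/K)$, and there is an exact sequence
\[ 0 \to A(K)/nA(K) \to \Sel^{(n)}(A/K) \to \Sha(A/K)[n] \to 0 . \]
The Tate--Shafarevich group $\Sha(A/K)$ is conjectured to be finite. For a
general~$A$, our control over it comes from the finiteness of the middle term.
So it matters how large this term can be as $n$ grows.

Write $N$ for the product of the norms of the primes of bad reduction. If $E$
is an elliptic curve and $p$ is prime, then $\Sel^{(p)}(E/K)$ is governed by
the units and class group of an \'etale $K$-algebra of degree $p^2-1$;
see~\cite{SS}. Bounding the $p$-torsion of the class group by the class number
gives
\begin{equation}
\label{classical}
 \log \# \Sel^{(p)}(E/K) \ll_K p^2 \log (pN).
\end{equation}

A covering can also be viewed as a curve of degree $n$ in $\PP^{n-1}$. For
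$n \le 4$, Cremona, Fisher and Stoll~\cite{CFS} show how to find small
equations for this curve. Their two steps, {\em minimisation} and
{\em reduction}, equip the underlying vector space with an integral structure
and with an inner product invariant under the Heisenberg group. Each covering
thus gives rise to a Euclidean lattice. We study lattices of this kind for all
$n$ and~$g$, and use them to count the coverings.

\begin{Theorem}
\label{main}
For every number field $K$ there is a constant $C$ with the following property.
Let $A/K$ be an abelian variety of dimension $g \ge 1$, let $L$ be an ample
line bundle on $A$, and let $n \ge 2$. Put $m = n^g \dim H^0(A,L)$. Then
\[ \log \# \Sel^{(n)}(A/K) \le C \bigl( m + \sqrt{m \log m}\, \log N \bigr). \]
In particular, every elliptic curve $E/K$ satisfies
\[ \log \# \Sel^{(n)}(E/K) \le C \bigl( n + \sqrt{n \log n}\, \log N \bigr). \]
\end{Theorem}

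Thus the exponent of $N$ in~\eqref{classical} drops from $p^2$ to
$\sqrt{p \log p}$. If instead $A$ is held fixed, we obtain the following.

\begin{Corollary}
\label{corsha}
Let $A$ be an abelian variety of dimension $g$ over a number field~$K$. As $p$
runs over the primes,
\[ \dim_{\F_p} \Sha(A/K)[p] = O \bigl( p^g / \log p \bigr). \]
The same bound therefore holds for the $\Z_p$-corank of $\Sha(A/K)[p^\infty]$.
\end{Corollary}

The closest published result is due to Coates, Liang and Sujatha~\cite{CLS2}.
It bounds the corank by $(\frac12+\eps)p$ for elliptic curves over $\Q$ with
complex multiplication, at large primes of good ordinary reduction.
Corollary~\ref{corsha} has a smaller order of magnitude, and needs no
hypothesis on the field, the dimension, the endomorphisms or the reduction
at~$p$. It does not show that $\Sha(A/K)$ is finite, or that its $p$-rank is
bounded.

The proof places the lattices of all the coverings in one Euclidean space, and
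examines their union near a random point. Minkowski's theorem provides a
Heisenberg invariant polynomial that is very small near this point. By the
product formula it vanishes at all the nearby lattice points. On the other
hand, the lattices of different coverings turn out to be almost uncorrelated.
If there were too many of them, their union would be so evenly spread that no
such polynomial could exist.

Section~\ref{sec:heis} introduces Heisenberg groups. In Section~\ref{sec:thm}
we state a general result about their Galois cohomology (the Counting Theorem),
compare it with earlier work, and deduce Theorem~\ref{main}. The lattices are
constructed and studied in Sections~\ref{sec:min} and~\ref{sec:red}. The two
halves of the argument just described occupy Sections~\ref{sec:inv}
and~\ref{sec:equi}. Section~\ref{sec:app} contains further applications.

\section{Heisenberg groups}
\label{sec:heis}

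Throughout, $d=[K:\Q]$ and $G_K = \Gal(\Kbar/K)$. From now on all constants,
implied or named, depend only on~$K$. For each place $v$ we fix an embedding
$\Kbar \subset \Kbar_v$. If $v$ is finite, then $|\cdot|_v$ takes the value
$1/\Nm v$ on a uniformiser of $K_v$, and $d_v=1$. If $v$ is infinite, then
$|\cdot|_v$ is the usual modulus, and $d_v = [K_v:\R]$. So
$\prod_v |a|_v^{d_v}=1$ for $a \in K^\times$.

\begin{Definition}
Let $V$ be a $K$-vector space of dimension $m \ge 2$, and put
$\Vbar = V \otimes \Kbar$. A {\em Heisenberg group} on $V$ is a $G_K$-stable
subgroup $\Gamma \subset \SL(\Vbar)$ of the following form. There are an abelian
group $X$ of order $m$ and a basis $(e_x)_{x \in X}$ of $\Vbar$, called a
{\em theta basis}, such that $\Gamma$ consists of all the maps
\begin{equation}
\label{monomial}
 e_x \mapsto c \, \chi(x) \, e_{x+y} \qquad
 (c \in \Kbar^\times,\ \chi \in \Hom(X,\Kbar^\times),\ y \in X)
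\end{equation}
that have determinant~$1$. We put $M = \Gamma/\mu_m$. We call $\Gamma$
{\em unramified} at a prime $v$ if inertia at $v$ acts trivially on it.
\end{Definition}

The scalars $c$ that occur are roots of unity. The group $M$ is a $G_K$-module
of order $m^2$, and the commutator pairing on it is non-degenerate.

\begin{Lemma}
\label{basic}
\strut
\begin{enumerate}
\item If $\gamma \in \Gamma$ has order $e$ in $M$, then its characteristic
polynomial is $(T^e-b)^{m/e}$ for some root of unity~$b$.
\item Embed $\Kbar$ in $\C$ and declare the theta basis orthonormal. Then
$\Gamma$ is unitary. As $\gamma$ runs over representatives for $M$, the
$\gamma/\sqrt{m}$ form an orthonormal basis of $\End(\C^m)$ for the
Hilbert--Schmidt inner product. In particular $\Gamma$ acts irreducibly.
\end{enumerate}
\end{Lemma}
\begin{Proof}
The element $\gamma^e$ is a scalar. By non-degeneracy, $\gamma$ is conjugate to
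$\zeta\gamma$ for a primitive $e$th root of unity~$\zeta$. This gives (i). It
follows that the non-scalar elements of $\Gamma$ have trace zero, which
gives~(ii).
\end{Proof}

\begin{Example}
\label{ex:av}
Let $L$ be an ample line bundle on $A$, and suppose $V = H^0(A,L)$ has
dimension $m \ge 2$. By \cite[\S1]{Mu}, the elements of the theta group of $L$
that act on $\Vbar$ with determinant~$1$ form a Heisenberg group. Here $M$ is
the kernel $K(L)$ of the polarisation defined by~$L$.

This group is unramified at every prime $v \nmid m$ of good reduction. Indeed,
let $P \in K(L)$. Then $P$ is killed by $m$, and so is defined over $K_v^\nr$.
Extend $L$ to the abelian scheme over $\cO_v^\nr$. The special fibre is an
irreducible principal divisor, so an isomorphism $\tau_P^* L \cong L$ over
$K_v^\nr$ extends to this scheme after scaling. The resulting automorphism of
$V \otimes K_v^\nr$ preserves the lattice of integral sections. Its determinant
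is therefore a unit, and all $m$th roots of a unit lie in $K_v^\nr$.
\end{Example}

\begin{Example}
\label{ex:mod}
Let $X$ be a $G_K$-module of order $m \ge 2$. Let $G_K$ act on
$\Vbar = \bigoplus_x \Kbar e_x$ by $\sigma(a e_x) = \sigma(a) e_{\sigma x}$,
and let $V$ be the space of fixed vectors. Then \eqref{monomial} defines a
Heisenberg group with $M = X \oplus \Hom(X,\Kbar^\times)$. It is unramified at
every prime $v \nmid m$ at which $X$ is unramified.
\end{Example}

\begin{Example}
\label{ex:tensor}
If $\Gamma$ and $\Gamma'$ are Heisenberg groups on $V$ and $V'$, of dimensions
$m$ and $m'$, then $\mu_{mm'} \cdot (\Gamma \otimes \Gamma')$ is one on
$V \otimes V'$. Its quotient by the scalars is $M \oplus M'$.
\end{Example}

\section{The counting theorem}
\label{sec:thm}

\subsection{Statement of results}

For a finite set $S$ of primes of $K$, put $N_S = \prod_{v \in S} \Nm v$. Let
$H^1(K,M;S)$ be the group of classes in $H^1(K,M)$ that are unramified at all
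primes outside~$S$.

\begin{Theorem}[Counting Theorem]
\label{count}
Let $\Gamma$ be a Heisenberg group on a $K$-vector space of dimension~$m$.
Suppose that $S$ contains the primes dividing $m$ and the primes at which
$\Gamma$ is ramified. Then
\[ \log \# H^1(K,M;S) \ll m + \sqrt{m \log m} \, \log N_S . \]
\end{Theorem}

For elliptic curves over $\Q$ of analytic rank at most one, $\Sha$ is finite by
the work of Gross, Zagier and Kolyvagin. The preprint~\cite{OA} reaches this
conclusion when a $p^\infty$-Selmer group has corank at most one. The bounds of
Coates, Liang and Sujatha~\cite{CLS1}, \cite{CLS2} apply in any rank. They come
from the main conjecture of Iwasawa theory, together with an archimedean
estimate for a Hecke $L$-value. The supersingular case is left open
in~\cite{CLS2}. Our proof makes no use of $L$-functions.

The minimisation theory of \cite{CFS} was extended to $n=5$ by
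Fisher~\cite{Fi}, and to odd $n$ by Radi\v{c}evi\'c~\cite{Ra}, who used it to
bound the discriminant of a field splitting a given element of~$\Sha$. For
$n \le 5$, Bhargava and Shankar found the average order of $\Sel^{(n)}(E/\Q)$ by
counting integral models; see for example~\cite{BS}. We need only a coarse form
of minimisation, and prove it from scratch.

Theorem~\ref{count} can also be read as a count of number fields. A standard
approach to such counts is to pick short vectors in a lattice attached to the
field, and to record the values of enough invariants at these vectors; see
\cite{EV}, \cite{Du}, \cite{Co}, \cite{LOT}, \cite{LO}. Each coordinate then
costs a power of the root discriminant. Our point of departure is the same, but
our exponent is much smaller than the number of coordinates.

Several other ideas are borrowed. The auxiliary polynomial is in the spirit of
the determinant method of Bombieri and Pila~\cite{BP} and
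Heath-Brown~\cite{HB}. Its height is estimated using the concentration of
weights of monomials, a device familiar from Roth's theorem and
from~\cite{FW}. The use of the irreducibility of the theta group to control the
shape of a lattice goes back to Bost~\cite{Bo}. The estimates for Gaussian sums
over lattices are those of Banaszczyk~\cite{Ba}, and we average over
sublattices as in the proof of the Minkowski--Hlawka theorem.

\subsection{Application to Selmer groups}

\begin{ProofOf}{Theorem~\ref{main}}
Apply Example~\ref{ex:av} to $L^n$, whose space of sections has dimension~$m$.
Let $S$ consist of the primes of bad reduction and the primes dividing~$m$.
Then $N_S \le N m^d$, and $\Sel^{(n)}(A/K) \subset H^1(K,A[n];S)$. The
inclusion $A[n] \subset K(L^n) = M$ induces a map from this group to
$H^1(K,M;S)$, with kernel of order at most~$m^2$. Since
$\sqrt{m \log m}\,\log m \ll m$, the bound follows from Theorem~\ref{count}.
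For an elliptic curve we take $L$ of degree~$1$.
\end{ProofOf}

Corollary~\ref{corsha} follows on putting $n=p$ and dividing by $\log p$.

In proving Theorem~\ref{count} {\em we may assume that $m \ge m_0$}, for any
constant~$m_0$. To see this, tensor $\Gamma$ with the group of
Example~\ref{ex:mod} for $X = \Z/m_0\Z$, and add to $S$ the primes
dividing~$m_0$. This enlarges $H^1(K,M;S)$, and multiplies $m$ and $N_S$ by
bounded factors. We make this assumption in
Sections~\ref{sec:min}--\ref{sec:equi}, and we put $D = dm$.

\section{Minimisation}
\label{sec:min}

\subsection{An integral structure}

An $\cO_K$-lattice $\Lambda \subset V$ defines, for each prime $v$, a norm
$\|\cdot\|_v$ on $V \otimes \Kbar_v$ with unit ball $\Lambda \otimes \Obar_v$.
Let $\delta_v \ge 1$ be the largest operator norm of an element of~$\Gamma$.
Since $\Gamma$ is $G_K$-stable, $\delta_v$ does not depend on the embedding of
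$\Kbar$ in~$\Kbar_v$.

\begin{Lemma}
\label{lattice}
There is a lattice $\Lambda$ such that $\delta_v=1$ for all $v \notin S$, and
\[ \sum_v \log \delta_v \ll \log N_S + (\log m)^2 . \]
\end{Lemma}
\begin{Proof}
Let $F/K$ be the Galois extension cut out by the action of $G_K$ on~$\Gamma$.
It is unramified outside~$S$. The group $\Gamma$ has order $m^3$, and so is
generated by $O(\log m)$ elements. Hence $\log [F:K] \ll (\log m)^2$.

Take any lattice in $V$, extend scalars to $\cO_F$, and let $\fM$ be the sum of
its translates under~$\Gamma$. Then $\fM$ is stable under $\Gamma$ and
$\Gal(F/K)$. Put $\Lambda = \fM \cap V$, and let $\fD$ be the different of
$F/K$. After localising at a prime of $K$, the ring $\cO_F$ has a basis $(b_j)$,
whose dual basis $(b_j^*)$ lies in~$\fD^{-1}$. The identity
$x = \sum_j b_j^* \Tr_{F/K}(b_j x)$ shows that $\fM \subset \fD^{-1}\Lambda$.
Therefore $\delta_v \le |\fD|_v^{-1}$. This is $1$ if $v \notin S$. For
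$v \in S$ it is at most $\Nm v \cdot |[F:K]|_v^{-1}$, by
\cite[Chapter~III, \S6]{Se}. So $\prod_v \delta_v \le N_S [F:K]^d$.
\end{Proof}

We fix such a lattice~$\Lambda$. We put $\Delta = (N_S \, m^{\log m})^{C_0}$,
where the constant $C_0$ is large enough that
\begin{equation}
\label{Delta}
 \Delta \ge \max \Bigl( 10^3,\ 10 D,\ N_S,\
    |\disc K| \prod_v \delta_v \Bigr).
\end{equation}

\subsection{Twists}

Let $\fl \notin S$ be a prime, which will be chosen in Section~\ref{sec:equi}.
Let $T$ consist of $S$, $\fl$ and the infinite places. Let
$\cH \subset H^1(K,M;S)$ be the subgroup of classes that are trivial at every
place in~$T$. By the local Euler characteristic formula
\cite[Theorem~I.2.8]{Mi} and local duality, we have
$\# H^1(K_v,M) \le m^4 |m|_v^{-2}$ for $v$ finite. For $v$ infinite the order is
at most~$m^2$. Hence
\begin{equation}
\label{index}
 \log \, [H^1(K,M;S):\cH] \ll (1 + \log N_S) \log m ,
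\end{equation}
and it remains to bound $\#\cH$.

\begin{Lemma}
\label{twist}
Let $\xi \in \cH$. There is an element $\phi \in \SL(\Vbar)$ such that
$\phi \, \sigma(\phi)^{-1}$ lies in $\Gamma$ for all $\sigma \in G_K$, and its
image $\xi_\sigma \in M$ is a cocycle representing~$\xi$. Moreover, for each
place $v$ we can write
\[ \phi = c_v u_v h_v \quad \text{with } c_v \in \Kbar_v^\times
   \text{ and } h_v \in \GL(V \otimes K_v), \]
in such a way that
\begin{enumerate}
\item $u_v \in \Gamma$ if $v \in T$, and
$u_v \in \GL(\Lambda \otimes \Obar_v)$ if $v \notin T$;
\item $c_v=1$ and $h_v=1$ for almost all $v$;
\item $\prod_v |c_v|_v^{d_v} = \prod_v |\det h_v|_v^{d_v} = 1$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
Choose a cocycle $\xi_\sigma$, and regard it as taking values in
$\PGL(\Vbar)$. On the decomposition group at $v$ we can write
$\xi_\sigma = u_v \sigma(u_v)^{-1}$ modulo scalars, with $u_v$ as in~(i). For
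$v \in T$ this holds by the definition of~$\cH$. For $v \notin T$ the class is
unramified and $M \subset \PGL(\Lambda \otimes \cO_v^\nr)$, so it holds because
every Azumaya algebra over $\cO_v$ is a matrix algebra.

By the Hasse principle for central simple algebras,
$\xi_\sigma = \phi\,\sigma(\phi)^{-1}$ modulo scalars for some
$\phi \in \GL(\Vbar)$. We scale $\phi$ to have determinant~$1$. Then
$\phi\,\sigma(\phi)^{-1} \in \Gamma$. The image of $u_v^{-1}\phi$ in
$\PGL(V \otimes \Kbar_v)$ is Galois invariant, and so by Hilbert's Theorem~90 it
lifts to some $h_v \in \GL(V \otimes K_v)$. For almost all $v$ we may take
$u_v = \phi$. Finally, we rescale $h_v$ at one infinite place to make
$\prod_v |c_v|_v^{d_v}=1$. The rest of (iii) follows, since
$|\det u_v|_v=1$ for all~$v$.
\end{Proof}

We fix such data for each $\xi \in \cH$, taking $\phi$, $c_v$, $u_v$ and $h_v$
all equal to $1$ when $\xi=0$.

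\section{Reduction}
\label{sec:red}

\subsection{The lattice of a twist}

Let $W$ be a $K$-vector space of dimension $r$, equipped with an
$\cO_K$-lattice and with a Euclidean or Hermitian norm on
$W_v = W \otimes K_v$ for each infinite~$v$. These data induce norms on
$\wedge^r W_v$ at all places. We put
\[ \Ht(W) = \prod_v \|\omega\|_v^{d_v} \qquad (0 \ne \omega \in \wedge^r W). \]
The covolume of the lattice in the orthogonal sum
$W_\R = \bigoplus_{v \mid \infty} W_v$ is $\kappa^r \Ht(W)$, where
$\kappa = 2^{-r_2}|\disc K|^{1/2}$ and $r_2$ is the number of complex places.

For $v$ infinite, $V \otimes \Kbar_v$ carries a $\Gamma$-invariant Hermitian
norm. By Lemma~\ref{basic}(ii) it is unique up to scaling, and the theta basis
is orthogonal with all its vectors of the same length. If $v$ is real, then by
uniqueness the norm comes from a Euclidean norm on~$V_v$. This makes $V_\R$ a
Euclidean space of dimension~$D$. We write its norm as $|\cdot|$, and scale it
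so that $\Lambda$ has covolume~$1$.

\begin{Definition}
For $\xi \in \cH$, let $Z_\xi$ be the set of $z \in V$ such that
$h_v z \in \Lambda \otimes \cO_v$ for all primes~$v$. The {\em lattice of $\xi$}
is
\[ \Lambda_\xi = \{ (h_v z)_{v \mid \infty} : z \in Z_\xi \} \subset V_\R . \]
\end{Definition}

This is an $\cO_K$-module. It has covolume $1$ by Lemma~\ref{twist}(iii), and
$\Lambda_0=\Lambda$. Let $\fa$ be a fractional ideal, and let
$x \in \fa\Lambda_\xi$ come from $z \in \fa Z_\xi$. We call $y = \phi z \in \Vbar$
the {\em lift} of~$x$. By Lemma~\ref{twist} the orbit $\Gamma y$ is $G_K$-stable,
and for all $\gamma \in \Gamma$ we have
\begin{equation}
\label{lift}
\begin{aligned}
 \|\gamma y\|_v &\le \delta_v \, |c_v|_v \, |\fa|_v && \text{for $v$ finite}, \\
 \gamma y &= c_v \, \gamma u_v \, x_v, \quad u_v \in \Gamma,
   && \text{for $v$ infinite}.
\end{aligned}
\end{equation}

\begin{Remark}
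\label{dual}
The construction is compatible with duality. The inverse transposes
$\gamma^{-t}$ form a Heisenberg group on $V^*$, with the same~$M$. Pair $V_\R$
with $V^*_\R$ using the trace to~$\R$. The dual norm is then invariant at each
infinite place, and the dual lattice $\Lambda^*$ has covolume $1$ and the
same~$\delta_v$. The factorisations $\phi^{-t} = c_v^{-1}u_v^{-t}h_v^{-t}$
satisfy Lemma~\ref{twist}, and lead to the dual lattice $\Lambda_\xi^*$. So all
results of this section apply equally to the~$\Lambda_\xi^*$.

For an $n$-covering of an elliptic curve over $\Q$, a basis of $\Lambda_\xi^*$
determines a model in $\PP^{n-1}$. The Gram matrix of this basis is the
reduction covariant of \cite[\S6]{CFS}.
\end{Remark}

\begin{Lemma}
\label{minimum}
Every non-zero $x \in \fa\Lambda_\xi$ satisfies
$|x| \ge (\Nm \fa)^{1/d}/\Delta$.
\end{Lemma}
\begin{Proof}
Let $y$ be the lift of~$x$, and let $0 \ne \omega \in \wedge^m V$. By
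irreducibility there are $\gamma_i \in \Gamma$ with
$\gamma_1 y \wedge \dots \wedge \gamma_m y = b \, \omega$ and $b \ne 0$. Every
$G_K$-conjugate $b'$ of $b$ arises in the same way. So by~\eqref{lift},
$|b'|_v \|\omega\|_v$ is at most $(\delta_v |c_v|_v |\fa|_v)^m$ for $v$ finite,
and at most $(|c_v|_v |x|)^m$ for $v$ infinite. The product formula, applied to
the norm of $b$, gives
\[ \kappa^{-1} = \Ht(V)^{1/m} \le (\Nm\fa)^{-1} |x|^d \prod_v \delta_v . \]
Now use~\eqref{Delta}.
\end{Proof}

\subsection{Distinct twists}

We show that the lattices of two different twists cannot nearly share a
sublattice of large rank. It is essential that the exponent in the statement
does not grow with~$m$.

\begin{Proposition}
\label{repel}
Let $\xi, \eta \in \cH$ be distinct, and let $R \ge \Delta$. Then the vectors
$x \in \Lambda_\xi$ with $|x| \le R$ and $\dist(x,\Lambda_\eta) \le R^{-70}$
generate a group of rank at most $3D/4$.
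\end{Proposition}

The proof rests on a geometric lemma. We let $\Gamma$ act diagonally
on~$\Vbar^j$.

\begin{Lemma}
\label{quintics}
Let $y,y' \in \Vbar^j$. Suppose that the components of each span a subspace
of dimension greater than $m/2$.
\begin{enumerate}
\item The $M$-orbit of $[y] \in \PP(\Vbar^j)$ consists of $m^2$ points, and
these impose independent conditions on quadrics.
\item If the orbits of $[y]$ and $[y']$ are distinct, then their $2m^2$ points
impose independent conditions on quintics.
\end{enumerate}
\end{Lemma}
\begin{Proof}
(i) We work over $\C$. Let $\Pi$ be the orthogonal projection onto the span of
the components of $y$, and let $u > m/2$ be its rank. The action of $\GL_j(\C)$
on tuples commutes with~$\Gamma$. So we may assume that $y$ consists of an
orthonormal basis of this span, followed by zeros. Let $\gamma$ run over
representatives for~$M$. The Gram matrix of the vectors $(\gamma y)^{\otimes 2}$
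has entries $\tr(\gamma'^{-1}\gamma\,\Pi)^2$. By Lemma~\ref{basic}(ii),
\[ \sum_\gamma |\tr(\gamma\,\Pi)|^2 = m \tr(\Pi^2) = mu . \]
Each diagonal entry is $u^2$, and so the absolute values of the other entries
in a row sum to $mu-u^2$. This is less than~$u^2$, so the matrix is
non-singular.

(ii) Let $P_1, \dots, P_{m^2}$ be the points of one orbit, and $P'$ a point of
the other. By (i) there are quadrics $Q_i$ with $Q_i(P_{i'}) \ne 0$ if and only
if $i=i'$. Choose a linear form $l$ that vanishes at $P'$ but at none of
the~$P_i$. Take any cubic not vanishing at $P'$, and subtract a combination of
the $lQ_i$ so that it vanishes at every~$P_i$. Multiply the result by a quadric
that vanishes on the second orbit except at~$P'$. This quintic vanishes at all
of the $2m^2$ points except~$P'$.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{repel}}
Put $\eps = R^{-70}$. Suppose that $x_1,\dots,x_j \in \Lambda_\xi$ are linearly
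independent over $\Z$, with $j > 3D/4$ and $|x_i| \le R$. Suppose that
$x_i' \in \Lambda_\eta$ and $|x_i-x_i'| \le \eps$.

We claim that the $x_i'$ generate a group of rank greater than $D/2$. If not,
choose an integer $J$ with $R^6 < J \le 2R^6$, and consider the sums
$\sum a_i x_i'$ with integers $0 \le a_i < J$. They have length at most $2DJR$.
By Lemma~\ref{minimum} and a packing argument, they take at most
\[ (1+4DJR\Delta)^{D/2} \le (JR^3)^{D/2} < J^{3D/4} \]
values. So two of the sums agree. The corresponding combination of the $x_i$ is
a non-zero vector of $\Lambda_\xi$ of length at most $DJ\eps < 1/\Delta$. This
contradicts Lemma~\ref{minimum}, and proves the claim.

Let $y,y' \in \Vbar^j$ be the tuples of lifts of the $x_i$ and of the~$x_i'$.
Both satisfy the hypothesis of Lemma~\ref{quintics}. We have
$\sigma[y] = \xi_\sigma^{-1}[y]$ and $\sigma[y'] = \eta_\sigma^{-1}[y']$, and $M$
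acts freely on each orbit. If $[y'] = \mu[y]$ with $\mu \in M$, then
$\eta_\sigma = \xi_\sigma \, \mu \, \sigma(\mu)^{-1}$, contrary to
$\xi \ne \eta$. So the orbits are distinct.

Next we choose coordinates. By Lemma~\ref{minimum} and the transference
inequality $\lambda_1(\Lambda)\lambda_D(\Lambda^*) \le D$ of
\cite[Theorem~2.1]{Ba}, the vectors of $\Lambda^*$ of length at most $D\Delta$
span~$V^*$. Multiplying them by $\disc K$, we find a basis $l_1,\dots,l_m$ of
$V^*$ whose elements map $\Lambda$ into $\cO_K$ and have norm at most $R^3$ at
every infinite place. These forms give coordinates on~$\Vbar^j$.

Form the matrix whose rows list the monomials of degree $5$ in the coordinates
of $\gamma y$ and of $\gamma y'$, as $\gamma$ runs over representatives for~$M$.
By Lemma~\ref{quintics} it has a non-zero minor $b$ of size~$2m^2$. The group
$G_K$ permutes the rows up to $m$th roots of unity. Hence $b^{2m} \in K^\times$,
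and the product formula holds for~$b$.

Let $c_v$ and $c_v'$ be the scalars attached to $\xi$ and~$\eta$. For $v$ finite,
\eqref{lift} gives
\[ |b|_v \le (\delta_v^2 \, |c_v c_v'|_v)^{5m^2}. \]
Now let $v$ be infinite. After removing the factors $c_v^5$ and $c_v'^5$, and up
to order and roots of unity, the rows list the monomials at the tuples
$(\gamma x_{i,v})_i$ and $(\gamma x'_{i,v})_i$. The coordinates of these tuples
are at most $R^5$, and corresponding coordinates differ by at most $R^3\eps$.
Subtracting corresponding rows, we obtain $m^2$ rows with entries at most
$R^{25}$ and $m^2$ rows with entries at most $R^{25}\eps$. Since
$(2m^2)! \le R^{4m^2}$, it follows that
\[ |b|_v \le |c_v c_v'|_v^{5m^2} (R^{54}\eps)^{m^2}. \]
Taking the product over all places gives $1 \le \Delta^{10}(R^{54}\eps)^d$.
This is false for $\eps = R^{-70}$.
\end{ProofOf}

\section{Small invariants}
\label{sec:inv}

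Put $q = \Nm\fl$. For each $\xi \in \cH$, the map $h_\fl$ identifies
$\Lambda_\xi/\fl\Lambda_\xi$ with the $\F_q$-vector space $\Lambda/\fl\Lambda$.
Let $U$ be a subspace of codimension~$k$, and let $\Lambda_\xi(U)$ be its
inverse image in~$\Lambda_\xi$. This lattice has covolume $t^D$, where
$t = q^{k/D}$. For a function $f$ on $V_\R$, we write $\|f\|_b$ for its
$L^b$-norm with respect to the probability measure $e^{-\pi|y|^2}dy$.

\begin{Proposition}
\label{aux}
Let $0 < \rho \le 1 \le B$, and let $a \in V_\R$ with $|a| \le Bt$. Then there
is a non-zero real polynomial $Q$ of degree $D$ on $V_\R$ with the following
properties.
\begin{enumerate}
\item For all $\xi \in \cH$ and $x \in \Lambda_\xi(U)$, either $Q(x)=0$ or
$|Q(x)| \ge 1$.
\item The polynomial $f(y) = Q(a+\rho t y)$ satisfies
\[ \log \|f\|_2 \le D \log\rho
   + O\bigl( m + \sqrt{m\log m}\, \log(\Delta q B/\rho) \bigr). \]
\end{enumerate}
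\end{Proposition}

Let $I$ be the $K$-vector space of $\Gamma$-invariant forms of degree $m$
on~$V$, and let $r = \dim I$. We shall take $Q$ to be the norm of an element
of~$I$. First we prove two lemmas.

\begin{Lemma}
\label{dimI}
We have $4^m/m^4 \le r \le 4^m$.
\end{Lemma}
\begin{Proof}
The space of all forms of degree $m$ has dimension $\binom{2m-1}{m}$, which lies
between $4^m/(4m)$ and~$4^m$. The group $\Gamma$ acts on it through~$M$. By
Lemma~\ref{basic}(i), an element of order $e>1$ has trace of absolute value
$\binom{2m/e-1}{m/e} \le 2^m$. Averaging the traces gives
$r \ge 4^m/(4m^3) - 2^m$. This suffices, since $m$ is large.
\end{Proof}

\begin{Lemma}
\label{conc}
Let $\cA$ be a set of $r$ vectors $\alpha \in \Z_{\ge 0}^m$, each with
$\sum \alpha_i = m$. Let $\tau \in \R^m$, and put
$s = \max \tau_i - \min \tau_i$. Then
\[ \frac1r \sum_{\alpha \in \cA} \alpha \cdot \tau
     \le \sum_{i=1}^m \tau_i + O\bigl(s \sqrt{m \log m}\bigr)
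   \qquad\text{and}\qquad
   \frac1r \sum_{\alpha \in \cA} \log \alpha! \ll m , \]
where $\alpha! = \prod \alpha_i!$.
\end{Lemma}
\begin{Proof}
Let $\alpha_1,\dots,\alpha_m$ be independent random variables, taking each
integer value $j \ge 0$ with probability $2^{-j-1}$. They have mean~$1$. Each
element of $\cA$ has probability $4^{-m}$, so $\cA$ has probability at
least~$m^{-4}$. For any function $G$ and any $\theta>0$, Jensen's inequality
gives
\begin{equation}
\label{jensen}
 \frac1r \sum_{\alpha \in \cA} G(\alpha)
   \le \theta^{-1} \bigl( 4 \log m + \log \EE\, e^{\theta G} \bigr).
\end{equation}

For the first claim we may shift and scale $\tau$, and so assume that
$\tau_i \in [0,1]$. Take $G = \sum (\alpha_i-1)\tau_i$ and
$\theta = \sqrt{(\log m)/m} \le 1/2$. Since $e^{1/2}<2$, we have
$\log \EE\, e^{\theta G} \ll m\theta^2$, and \eqref{jensen} applies.

For the second, take $G = \sum G_i$ with $G_i = \log (\min(\alpha_i,m)!)$, and
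$\theta = 1/(2\log m)$. Then $\theta G_i \le \alpha_i/2$ and
$G_i \le \alpha_i^2$, so that
\[ \EE\, e^{\theta G_i} \le 1 + \theta\, \EE (\alpha_i^2 e^{\alpha_i/2})
   = 1+O(\theta). \]
The right hand side of \eqref{jensen} is therefore at most
$8(\log m)^2 + O(m)$.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{aux}}
We give $V$ a new system of norms $\|\cdot\|'_v$. At the finite places we use
the lattice $\Lambda_0(U)$. At an infinite place we choose orthonormal
coordinates on $V_v$ with $a_v$ on the first axis, and put
\[ \|x\|'_v = \Bigl| \Bigl( \frac{x_1}{Bt}, \frac{x_2}{\rho t}, \dots,
    \frac{x_m}{\rho t} \Bigr) \Bigr| . \]
Write $V'$ for $V$ with these norms. The covolume of $\Lambda_0(U)$ is now
$\rho^{-D}(B/\rho)^{-d}$. Hence
\begin{equation}
\label{htV}
 -\log \Ht(V') = D \log\rho + d \log(B/\rho) + O(m).
\end{equation}

A norm on $V_v$ induces a norm on forms. Write $P = \sum p_\alpha x^\alpha$ in
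orthonormal coordinates. (At a finite place this means coordinates with respect
to a basis of the lattice.) The norm of $P$ is $\max |p_\alpha|_v$ for $v$
finite, and $(\sum \alpha! \, |p_\alpha|_v^2)^{1/2}$ for $v$ infinite. It does
not depend on the choice of coordinates. In the second case, the
Cauchy--Schwarz inequality gives
\begin{equation}
\label{eval}
 |P(x)|_v \le \|P\| \, \|x\|^m / \sqrt{m!}\, .
\end{equation}
We give $I$ the norms induced by the $\|\cdot\|'_v$, and estimate its height.

Let $F$ be a finite extension of $K$ over which $\Gamma$ and the theta basis are
defined. For a place $w \mid v$ of $F$ we use the absolute value extending
$|\cdot|_v$, and put $n_w = d_v[F_w:K_v]/[F:K]$. Heights can be computed over
$F$ using the weights~$n_w$. The space $V \otimes F_w$ carries two norms: the
extension $\|\cdot\|'_w$ of $\|\cdot\|'_v$, and the norm $\|\cdot\|^\theta_w$
for which the theta basis is orthonormal. By the Smith normal form or the
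singular value decomposition, there is a basis that is orthonormal for the
second norm and orthogonal for the first. Let its lengths in the first norm be
$e^{-\tau_1}, \dots, e^{-\tau_m}$, and put $s_w = \max\tau_i - \min\tau_i$. We
claim that
\begin{equation}
\label{distort}
 \sum_w n_w s_w \ll \log(\Delta q B/\rho).
\end{equation}

If $w$ is infinite then $s_w = \log(B/\rho)$. Suppose $w$ is finite. Let
$\|\cdot\|_w$ be the norm defined by $\Lambda$, and put
$\|x\|_\Gamma = \max_{\gamma} \|\gamma x\|_w$. This norm is $\Gamma$-invariant,
and lies between $\|x\|_w$ and $\delta_v\|x\|_w$. All vectors of the theta basis
have the same length $\beta$ for it. The projection onto a coordinate axis is
$1/m$ times a sum of elements of $\Gamma$ multiplied by roots of unity.
Therefore
\[ |m|_v \, \beta \, \|x\|^\theta_w \le \|x\|_\Gamma
   \le \beta \, \|x\|^\theta_w . \]
So $s_w \le \log(\delta_v/|m|_v)$ if $v \ne \fl$. Since
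$\fl\Lambda \subset \Lambda_0(U) \subset \Lambda$, the same argument gives
$s_w \le \log q$ if $v = \fl$. This proves~\eqref{distort}.

In the theta coordinates, $\Gamma$ permutes the monomials up to roots of unity.
So $I \otimes F$ has a basis $P_1,\dots,P_r$ of forms with disjoint supports,
whose coefficients are roots of unity. Each $P_i$ involves at most $m$
monomials, and these have the same value of~$\alpha!$. Put
$\omega = P_1 \wedge \dots \wedge P_r$. Then $\|\omega\|^\theta_w=1$ for $w$
finite. For $w$ infinite, the second part of Lemma~\ref{conc} gives
$\log\|\omega\|^\theta_w \ll rm$.

Now fix $w$, and take coordinates with respect to the basis that is orthogonal
for both norms. The exterior products of $r$ distinct monomials are then
orthogonal for both induced norms. For the product with set of exponents $\cA$,
the ratio of the two norms is $\exp(\sum_{\alpha \in \cA} \alpha\cdot\tau)$.
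Moreover $\sum \tau_i = -\log \| \wedge_x e_x \|'_w$. So by the first part of
Lemma~\ref{conc},
\[ \frac1r \log\|\omega\|'_w \le \frac1r \log\|\omega\|^\theta_w
   - \log \| \wedge_x e_x \|'_w + O\bigl(s_w\sqrt{m\log m}\bigr). \]
We multiply by $n_w$ and sum over~$w$. By \eqref{htV} and \eqref{distort},
\begin{equation}
\label{htI}
 \frac1r \log \Ht(I) \le D\log\rho
   + O\bigl( m + \sqrt{m\log m}\, \log(\Delta q B/\rho) \bigr).
\end{equation}

By Minkowski's theorem in the space $I_\R$, which has dimension $dr$, there is
a non-zero $P \in I$ with $\|P\|'_v \le 1$ for all finite $v$, and
\begin{equation}
\label{mink}
 \prod_{v \mid \infty} (\|P\|'_v)^{d_v}
   \le (dr)^{d/2} \, \kappa \, \Ht(I)^{1/r} .
\end{equation}
We put $Q(x) = \prod_{v \mid \infty} \Nm_{K_v/\R} P(x_v)$.

To prove (i), let $x \in \Lambda_\xi(U)$ come from $z \in Z_\xi$, and let
$y = \phi z$. Since $P$ is invariant and $\Gamma y$ is $G_K$-stable, we have
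$P(y) \in K$. For $v \in T$, invariance gives $P(y) = c_v^m P(h_v z)$. For
$v \notin T$ we have $P(y) = c_v^m P(u_v h_v z)$, with
$u_v h_v z \in \Lambda \otimes \Obar_v$. Hence $|P(y)|_v \le |c_v|_v^m$ for $v$
finite, and $P(y) = c_v^m P(x_v)$ for $v$ infinite. If $P(y)=0$ then $Q(x)=0$.
Otherwise $|Q(x)| \ge 1$, by the product formula and Lemma~\ref{twist}(iii).

To prove (ii), note that $\|a_v + \rho t y_v\|'_v \le 1+|y|$ for all
$y \in V_\R$. So \eqref{eval} gives
\[ |f(y)| \le \frac{(1+|y|)^D}{(m!)^{d/2}}
     \prod_{v \mid \infty} (\|P\|'_v)^{d_v} . \]
The Gaussian mean of $|y|^{2D}$ is at most $D^D$, so $(1+|y|)^D$ has $L^2$-norm
at most $(2\sqrt{D})^D$. Also $(m!)^{d/2} \ge (m/e)^{D/2}$. The first factor
therefore has $L^2$-norm at most $e^{O(m)}$, and (ii) follows from \eqref{htI}
and~\eqref{mink}.
\end{ProofOf}

\section{Equidistribution}
\label{sec:equi}

\subsection{A quadrature formula}

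We now fix the remaining parameters. Let $\ell$ be a rational prime with
$\Delta^{40d} \le \ell \le 2\Delta^{40d}$, and let $\fl$ be a prime of $K$
above~$\ell$. Then $\ell \le q \le \ell^d$, and $\fl \notin S$ by~\eqref{Delta}.
We put
\[ k = \lfloor m/2 \rfloor, \quad t = q^{k/D}, \quad s = q^{(k-m)/D}, \quad
   R = \ell\Delta^2, \quad B_0 = R^{72}. \]
Note that $t \ge \Delta^{13}$ and $1/\ell \le s \le \Delta^{-13}$, and that
$\log(qB_0) \ll \log\Delta$. Given $\rho$, $a$ and $U$, we define a linear
functional on polynomials by
\[ \Phi(f) = \frac{1}{\rho^D \, \#\cH} \sum_{\xi \in \cH} \,
   \sum_{\substack{y \in V_\R \\ a + \rho t y \in \Lambda_\xi(U)}}
   f(y) \, e^{-\pi|y|^2} . \]

\begin{Proposition}
\label{equi}
Suppose that $1/\Delta \le \rho \le 1$ and $\#\cH \ge (10^3/\rho)^D$. Then there
are a subspace $U$ of codimension $k$ and a point $a \in V_\R$, with
$|a| \le \sqrt{D}B_0t$, such that
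\[ \Bigl| \Phi(f) - \int f(y) \, e^{-\pi|y|^2} dy \Bigr|
     \le \tfrac12 \, 3^{-D} \, \|f\|_2 \]
for all polynomials $f$ of degree at most~$4D$.
\end{Proposition}

For a subset $Y$ of a Euclidean space, put
$\Theta(Y) = \sum_{y \in Y} e^{-\pi|y|^2}$. The {\em minimum} of a lattice is the
least length of a non-zero vector. We use the following standard estimates;
compare~\cite{Ba}.

\begin{Lemma}
\label{gauss}
Let $\cL$ be a lattice of rank $j \le D$, and let $x \in \cL \otimes \R$.
\begin{enumerate}
\item We have $\Theta(\cL+x) \le \Theta(\cL)$. The points of $\cL+x$ of length
at least $b \ge 0$ contribute at most $2^D e^{-2b^2}\Theta(\cL)$.
\item If $\cL$ has minimum at least $c$, then
$\Theta(\cL) \le 2\max(1,\sqrt{D}/c)^j$.
\end{enumerate}
\end{Lemma}
\begin{Proof}
Poisson summation shows that $\Theta(\cL+x) \le \Theta(\cL)$, and that
$\Theta(\cL/\lambda) \le \lambda^j\Theta(\cL)$ for $\lambda \ge 1$. If
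$|y| \ge b$ then $e^{-\pi|y|^2} \le e^{-2b^2}e^{-\pi|y/2|^2}$. This gives~(i).
If $c \ge \sqrt{D}$, then (i) gives $\Theta(\cL)-1 \le (2/e^2)^D\Theta(\cL)$,
and so $\Theta(\cL) \le 2$. The general case of (ii) follows by rescaling.
\end{Proof}

\begin{ProofOf}{Proposition~\ref{equi}}
We choose $U$ uniformly at random. Independently, we choose $a$ with density
proportional to $\exp(-\pi|a|^2/(B_0t)^2)$. Let $\mathcal{E}$ be the norm of the
functional $f \mapsto \Phi(f) - \int f(y) e^{-\pi|y|^2}dy$ on polynomials of
degree at most~$4D$, with respect to $\|\cdot\|_2$. We estimate the mean
of~$\mathcal{E}^2$.

The dual lattices that occur are
\[ \cN_\xi = t\Lambda_\xi^* \ \subset\ \cM_\xi(U) = t\Lambda_\xi(U)^*
    \ \subset\ \cM_\xi = t\,\fl^{-1}\Lambda_\xi^* . \]
The lattice $\cM_\xi$ has covolume~$s^D$. By Lemma~\ref{minimum} and
Remark~\ref{dual}, the minima of $\cN_\xi$, $\cM_\xi$ and $\cM_\xi^*$ are at
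least $t/\Delta$, $s/\Delta$ and $1/(s\Delta)$ respectively. The quotient
$\cM_\xi(U)/\cN_\xi$ is a uniformly random subspace of dimension $k$ in
$\cM_\xi/\cN_\xi \cong \F_q^m$. So a given vector of $\cM_\xi \setminus \cN_\xi$
lies in $\cM_\xi(U)$ with probability at most $q^{k-m} = s^D$.

Let $\psi_\alpha$ be the Hermite polynomials, orthonormal for $e^{-\pi|y|^2}dy$.
The Fourier transform $F_\alpha$ of $\psi_\alpha(y) e^{-\pi|y|^2}$ satisfies
\[ |F_\alpha(\nu)| = (2\pi)^{|\alpha|/2} \, |\nu^\alpha| \,
    e^{-\pi|\nu|^2} / \sqrt{\alpha!}\, . \]
Therefore
\begin{equation}
\label{hermite}
 \sum_{|\alpha| \le 4D} |F_\alpha(\nu)|^2
   = e^{-2\pi|\nu|^2} \sum_{j=0}^{4D} \frac{(2\pi|\nu|^2)^j}{j!}
   \le 16^D e^{-\pi|\nu|^2}.
\end{equation}
By Poisson summation,
\[ \mathcal{E}^2 = \sum_{|\alpha| \le 4D} \Bigl| \frac{1}{\#\cH}
   \sum_{\xi \in \cH} \, \sum_{0 \ne \mu \in \cM_\xi(U)} F_\alpha(\rho\mu) \,
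   e^{-2\pi i \langle \mu,a \rangle/t} \Bigr|^2 . \]
We expand the square. The mean of $e^{-2\pi i\langle \mu-\mu',a\rangle/t}$ is
$e^{-\pi B_0^2|\mu-\mu'|^2}$, and we bound the sum over $\alpha$ using the
Cauchy--Schwarz inequality and~\eqref{hermite}. Writing $\rho_1=\rho/\sqrt2$, we
obtain
\begin{equation}
\label{variance}
 \EE(\mathcal{E}^2) \le \frac{16^D}{(\#\cH)^2} \sum_{\xi,\eta} S_{\xi\eta},
\end{equation}
where
\[ S_{\xi\eta} = \EE \sum_{0 \ne \mu \in \cM_\xi(U)}
      e^{-\pi\rho_1^2|\mu|^2} \, \theta_\eta(\mu)
   \qquad\text{and}\qquad
   \theta_\eta(\mu) = \Theta\bigl(B_0(\cM_\eta-\mu)\bigr). \]

The lattice $B_0\cM_\eta$ has minimum at least $\sqrt{D}$, so
$\theta_\eta(\mu) \le 2$ for all~$\mu$. The same lower bound holds for
$\rho_1^{-1}\cM_\xi^*$, and so Poisson summation gives
\begin{equation}
\label{mass}
 s^D \, \Theta(\rho_1\cM_\xi) = \rho_1^{-D} \, \Theta(\rho_1^{-1}\cM_\xi^*)
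   \le 2\rho_1^{-D} \le 2(2\Delta)^D .
\end{equation}
Since $\Delta \ge 10D$, the number $\epsilon_0 = 4(4\Delta)^D e^{-\Delta^2}$ is
at most~$\Delta^{-D}$. We split the sum defining $S_{\xi\eta}$ into four cases,
assigning each $\mu$ to the first case that applies.

\medskip
\paragraph{Case 1: $\mu \in \cN_\xi$.}
The lattice $\rho_1\cN_\xi$ has minimum at least~$\Delta$. By
Lemma~\ref{gauss} the contribution is at most
$2^{D+2}e^{-2\Delta^2} \le \epsilon_0$.

\medskip
\paragraph{Case 2: $|\mu| > \Delta^2$.}
Here $\rho_1|\mu| \ge \Delta/\sqrt2$. By Lemma~\ref{gauss}(i) and~\eqref{mass}
the contribution is at most
$2 \cdot 2^D e^{-\Delta^2} \cdot 2(2\Delta)^D = \epsilon_0$.

\medskip
\paragraph{Case 3: $\dist(\mu,\cM_\eta) > R^{-71}$.}
Lemma~\ref{gauss} gives $\theta_\eta(\mu) \le 2^{D+1}e^{-2R^2}$. By~\eqref{mass}
the contribution is again at most~$\epsilon_0$.

\medskip
\paragraph{Case 4: all other $\mu$.}
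If $\xi=\eta$, then by~\eqref{mass} the contribution is at most~$4\rho_1^{-D}$.
Suppose that $\xi \ne \eta$. The vector $(\ell/t)\mu$ lies in $\Lambda_\xi^*$,
has length at most $R$, and is within $R^{-70}$ of~$\Lambda_\eta^*$. By
Proposition~\ref{repel} and Remark~\ref{dual}, these $\mu$ all lie in a
sublattice $\cL \subset \cM_\xi$ of rank at most $3D/4$, which does not depend
on~$U$. The minimum of $\rho_1\cL$ is at least $s/(2\Delta^2)$. So by
Lemma~\ref{gauss}(ii) the contribution is at most
\[ 2 s^D \, \Theta(\rho_1\cL) \le 4 s^D (\Delta^3/s)^{3D/4}
    = 4 (s\Delta^9)^{D/4} \le 4\Delta^{-D}. \]

\medskip
In total, $S_{\xi\xi} \le 5\rho_1^{-D}$, and $S_{\xi\eta} \le 7\Delta^{-D}$ for
$\xi \ne \eta$. Since $\#\cH \ge (10^3/\rho)^D$ and $\Delta \ge 10^3$, it follows
from~\eqref{variance} that
\[ \EE(\mathcal{E}^2) \le 12 \cdot 40^{-D} \le 9^{-D}/16 . \]
So $\mathcal{E} > \frac12 3^{-D}$ with probability at most~$1/4$. The mean of
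$|a|^2$ is $D(B_0t)^2/(2\pi)$, so $|a| > \sqrt{D}B_0t$ with probability at most
$1/(2\pi)$. Some choice of $U$ and $a$ avoids both events.
\end{ProofOf}

\subsection{Proof of the counting theorem}

We use the hypercontractive inequality for Gaussian measure
\cite[Chapter~5]{Ja}. It states that a polynomial $f$ of degree at most $D$, in
any number of variables, satisfies
\begin{equation}
\label{hyper}
 \|f\|_b \le (b-1)^{D/2} \|f\|_2 \qquad \text{for all } b \ge 2.
\end{equation}

Put $B = \sqrt{D}B_0$. For $1/\Delta \le \rho \le 1$ we have
$\log(\Delta qB/\rho) \ll \log\Delta$. So there is a constant $C_1$ such that,
for $\rho$ in this range, the bound in Proposition~\ref{aux}(ii) is less than
\[ D\log(\rho/10) + C_1 \bigl( m + \sqrt{m\log m}\,\log\Delta \bigr). \]
We define $\rho$ by
\[ D \log(1/\rho) = C_1 \bigl( m + \sqrt{m\log m}\,\log\Delta \bigr). \]
Since $\log\Delta \gg (\log m)^2$, we do have $\rho \ge 1/\Delta$ provided that
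$m_0$ is large enough.

Suppose that $\#\cH \ge (10^3/\rho)^D$. Choose $U$ and $a$ by
Proposition~\ref{equi}, and then $Q$ and $f$ by Proposition~\ref{aux}. By our
choice of $\rho$,
\begin{equation}
\label{small}
 0 < \|f\|_2 < 10^{-D}.
\end{equation}
At each point $y$ in the sum defining $\Phi$, either $f(y)=0$ or
$|f(y)| \ge 1$. Hence $\Phi(f^2) \le \Phi(f^4)$. On the other hand,
Proposition~\ref{equi} and~\eqref{hyper} give
\begin{align*}
 \Phi(f^2) &\ge \|f\|_2^2 - \tfrac12 \, 3^{-D} \|f\|_4^2
     \ge \tfrac12 \|f\|_2^2 , \\
 \Phi(f^4) &\le \|f\|_4^4 + \tfrac12 \, 3^{-D} \|f\|_8^4
     \le 2 \cdot 17^D \|f\|_2^4 .
\end{align*}
Therefore $\|f\|_2 \ge \frac12 17^{-D/2} \ge 10^{-D}$, which
contradicts~\eqref{small}.

We conclude that
\[ \log\#\cH < D\log(10^3/\rho) \ll m + \sqrt{m\log m}\,\log\Delta . \]
Now $\log\Delta \ll \log N_S + (\log m)^2$, and
$\sqrt{m\log m}\,(\log m)^2 \ll m$. Together with~\eqref{index}, this proves
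Theorem~\ref{count}. \hfill$\Box$

\section{Further applications}
\label{sec:app}

The constant in the Counting Theorem does not depend on the structure of~$M$.
So the theorem also gives information when $n=2$ and the dimension is large.
The classical descent in this case takes place in an algebra of
degree~$4^g-1$.

\begin{Corollary}
Let $A/K$ be a principally polarised abelian variety of dimension~$g \ge 1$.
Then
\[ \rank A(K) \le \dim_{\F_2} \Sel^{(2)}(A/K)
     \ll 2^g + \sqrt{g}\; 2^{g/2} \log N . \]
\end{Corollary}
\begin{Proof}
Let $L$ be the pull-back of the Poincar\'e bundle along the graph of the
polarisation. It is ample and defined over $K$, with $K(L)=A[2]$ and $m=2^g$.
Apply Theorem~\ref{count} to Example~\ref{ex:av}.
\end{Proof}

Abelian varieties entered the proof only through their theta groups. Using
Example~\ref{ex:mod} instead, we obtain a bound for every finite Galois module.

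\begin{Corollary}
\label{cormod}
Let $X$ be a $G_K$-module of order $m \ge 2$. If $S$ contains the primes
dividing $m$ and the primes at which $X$ is ramified, then
\[ \log \# H^1(K,X;S) \ll m + \sqrt{m\log m}\,\log N_S . \]
\end{Corollary}

\begin{Example}
Let $\chi : G_K \to \F_p^\times$ be a character with conductor of
norm~$N_\chi$, and let $F$ be the field it cuts out. Since $p \nmid [F:K]$, class
field theory embeds $\Hom_{G_K}(\Cl(F),\F_p(\chi))$ in $H^1(K,\F_p(\chi);S)$,
where $S$ is the set of primes dividing $p$ or the conductor. So the
$\chi$-eigenspace of $\Cl(F)/p\Cl(F)$ has dimension
\[ O \bigl( p/\log p + \sqrt{p/\log p} \; \log N_\chi \bigr). \]
\end{Example}

\begin{Remark}
The two terms in Theorem~\ref{main} have different origins. The term $m$ records
the loss of a constant factor in each dimension, in both
Propositions~\ref{aux} and~\ref{equi}. The factor $\sqrt{m\log m}$ is the
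deviation allowed by Lemma~\ref{conc}. We do not expect either to be sharp. Over
a function field the $\Z_p$-corank of $\Sha$ is bounded independently of $p$, as
is recalled in~\cite{CLS1}. Our method does not reach the analogous statement
for number fields.
\end{Remark}

\end{document}
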